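# The computational threshold for counting colourings of planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine asymptotically when the proper $q$-colourings of planar graphs of maximum degree $\Delta$ can be approximately counted. For large $q$ there is an FPRAS if $\Delta\le(2-\varepsilon)q\log q$, and the problem is NP-hard if $\Delta\ge(2+\varepsilon)q\log q$. We also show that the largest modulus of a chromatic root of such a graph is $(1+o(1))\Delta/\log\Delta$, answering a question of Sokal. Both results hold on every fixed surface.

## 1. Introduction

Let $P_G(q)$ be the chromatic polynomial of a finite simple graph $G$. Logarithms are natural, and FPRAS stands for fully polynomial randomized approximation scheme.

Dvořák and Mohar [9] proved that a planar graph of maximum degree $\Delta$ has spectral radius at most $\sqrt{8\Delta}+O(1)$. They were answering a question of Hayes, who had used the spectral radius to sample and count colourings of planar graphs when $q\ge\Delta+O(\sqrt\Delta)$ [13]. The underlying problem is how many colours are needed for efficient algorithms on planar graphs. The best previous results we know of are these.

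- Hayes, Vera and Vigoda [14] proved rapid mixing of the Glauber dynamics, and hence gave an FPRAS, for $q>100\Delta/\log\Delta$ and large $\Delta$. Their constant is $8+o(1)$ when $\Delta$ is at least polylogarithmic in the order of the graph. They suggested that the mixing threshold may be the tree reconstruction threshold $q\sim\Delta/\log\Delta$.
- Guo and Zhang [12] recently proved Welsh's conjecture that, with no degree bound, approximate counting on planar graphs is NP-hard for every $q\ge4$.

We show that the threshold for counting is $q\sim\Delta/(2\log\Delta)$, which is half the reconstruction threshold.

**Theorem 1.** Fix $\varepsilon\in(0,1)$ and $g\ge0$. The following hold for every sufficiently large fixed integer $q$.

(a) If $\Delta\le(2-\varepsilon)q\log q$, there is an FPRAS for $P_G(q)$ on graphs of Euler genus at most $g$ and maximum degree at most $\Delta$.

(b) If $\Delta\ge(2+\varepsilon)q\log q$, it is NP-hard to approximate $P_G(q)$ within a factor $2$ on planar graphs of maximum degree at most $\Delta$. So there is no FPRAS unless $\mathrm{NP}=\mathrm{RP}$.

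More precisely, the conclusion of (b) holds whenever $q\ge4$ and
$$\Big(\frac{q-1}{q-2}\Big)^{\lfloor\Delta/4\rfloor}>1+\sqrt q. \tag{1}$$

For example, (1) holds for $q=4$ and $\Delta=12$. Part (a) uses a new algorithm, and we make no claim about the mixing threshold of the single-site dynamics on colourings.

Our second result concerns complex roots. Sokal [19] proved that chromatic roots have modulus less than $7.97\Delta$, and Bencs and Regts [5] have reached $4.25\Delta$. Brown, Hickman, Sokal and Wagner [7] proved the bound $(1+o(1))\Delta/\log\Delta$ for generalized theta graphs and showed that $K_{2,\Delta}$ attains it. They conjectured a sublinear bound for series-parallel graphs, "and conceivably even for all planar graphs". Sokal [20] conjectured the order $\Delta/\log\Delta$ for series-parallel graphs and posed the planar case as an open problem.

**Theorem 2.** (a) Fix $\varepsilon\in(0,1)$ and $g\ge0$, and let $\Delta$ be sufficiently large. If $G$ has Euler genus at most $g$ and maximum degree at most $\Delta$, then every complex root of $P_G$ satisfies
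$$|q|<(1+\varepsilon)\Delta/\log\Delta.$$

(b) For every $d$ there is $C_d$ such that the chromatic roots of a $d$-degenerate graph of maximum degree $\Delta\ge2$ satisfy $|q|<C_d\Delta/\log\Delta$.

The constant in (a) is optimal because of $K_{2,\Delta}$. Part (b) covers every proper minor-closed class.

**Method.** A common neighbour of two vertices rewards them by a factor of about $e^{1/q}$ for sharing a colour. In a planar graph, a large monochromatic set can earn at most about $e^{\Delta/2q}$ per vertex, and it pays a factor $q$ per vertex in entropy. This explains the threshold.

For $\Delta<(1-\varepsilon)q\log q$ we show that an expansion over bridgeless subgraphs converges (Sections 3 and 4). For larger $\Delta$, small sets of vertices can lock to a common colour, even when they are far apart. We locate these sets by a decomposition of the graph (Section 5). Once the pattern of equal colours in each set is fixed, the expansion converges again. The patterns then form a spin system that satisfies Hayes's spectral condition (Section 6). Section 7 proves hardness.

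## 2. Preliminaries

Put $d=6+6g$. A graph of Euler genus at most $g$ has the following two properties.

**(E1)** Every subgraph has average degree at most $d$.

**(E2)** Let $X$ be a vertex set. If each of $k$ disjoint connected vertex sets meets $X$ or has at least three neighbours in $X$, then $k\le d|X|$.

Both follow from Euler's formula. In (E2), at most $|X|$ of the sets meet $X$. If $k'\ge1$ sets remain, contracting them gives a bipartite minor, so $3k'\le2(|X|+k'+g-2)$.

A *polymer* in a graph $\Gamma$ is a connected bridgeless subgraph $H$ with at least one edge. We write $|H|$ for its number of vertices. Given weights $\zeta(H)$, let $\Xi(Y)$ be the sum of $\prod\zeta(H)$ over families of vertex-disjoint polymers in $\Gamma[Y]$. Put $\Xi=\Xi(V(\Gamma))$. We use the following standard form of the Kotecký–Preiss theorem.

**Theorem KP** [16]. Suppose that $|\zeta|\le\bar\zeta$ and that, for every vertex $v$,
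$$\sum_{H\ni v}\bar\zeta(H)e^{2a|H|}\le\eta\le a .$$
Then $\Xi(Y)\ne0$ and $\log\Xi(Y)=\sum_{Y'\subseteq Y}\Psi_{Y'}$, where $\Psi_Y$ is the sum of the terms of the cluster expansion with support $Y$. The term $\Psi_Y$ depends only on the weights inside $Y$, is real if they are real, and vanishes unless $\Gamma[Y]$ is connected. Moreover $|\Psi_Y|\le\bar\Psi_Y$, where $\bar\Psi_Y$ depends only on $\bar\zeta$ and
$$\sum_{Y\ni v}\bar\Psi_Ye^{a|Y|}\le\eta. \tag{2}$$

## 3. Counting bridgeless subgraphs

We traverse the edges of a rooted tree away from the root and call them *steps*.

**Lemma 3.** Let $H$ be a connected bridgeless loopless multigraph. Suppose each edge is declared *cheap* in at least one direction, and of any two parallel edges at least one is cheap in both directions. Then every vertex $v$ is the root of a subtree, with vertex set $X$, that has at least $(|X|-1)/4$ cheap steps and for which $H-X$ has no edges.

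*Proof.* Start with $X=\{v\}$. While $H-X$ has a component $C$ with at least two vertices, we attach a path with $k$ new vertices and at least $k/4$ cheap steps.

Suppose two distinct vertices of $C$ have neighbours in $X$. Join them by a path in $C$ with $k\ge2$ vertices. In one direction it has at least $(k-1)/2\ge k/4$ cheap steps. Attach it at the corresponding end.

Otherwise exactly one vertex $x_1\in C$ has neighbours in $X$. An edge of $C$ at $x_1$ lies on a cycle $x_1\dots x_k$, and this cycle must lie in $C$. If $k=2$, use an edge of the cycle that is cheap in both directions. If $k\ge3$, one of the paths $x_1x_2\dots x_k$ and $x_1x_k\dots x_2$ has at least $\lceil(k-2)/2\rceil\ge k/4$ cheap steps. ∎

Let $\Gamma$ be a simple graph with linearly ordered vertices. The later neighbours of a vertex are its *parents*. Suppose that for each vertex $b$ and each pair $\{x,y\}$ of its parents we have a number $w_b(x,y)\in[1,K]$. Put
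$$w(X)=\sum_{\{x,y\}\subseteq X}\ \sum_b w_b(x,y).$$
We call this a *$(K,\gamma,Q)$-network* if the following hold.

**(N1)** Each vertex has at most $K$ parents and has degree at most $KQ\log Q$.

**(N2)** For every $X$, at most $K|X|$ vertices have three or more parents in $X$.

**(N3)** For every nonempty $X$, $\;w(X)\le(1-\gamma)(|X|-1)Q\log Q$.

A vertex $b$ of a polymer $H$ is *light* if it has exactly two neighbours $x,y$ in $H$ and both are its parents. We then write $w_b(H)=w_b(x,y)$. Light vertices are pairwise nonadjacent in $H$.

Replace each light vertex by a *virtual* edge between its two neighbours, and call the remaining edges *real*. The result is the *core* $H^*$, a connected bridgeless loopless multigraph with $s(H)\ge2$ vertices. Define
$$\bar\zeta(H)=\Big(\frac KQ\Big)^{s(H)-1}\prod_{b\text{ light}}\Big(1+\frac KQ\Big)\frac{w_b(H)}Q. \tag{3}$$

**Lemma 4.** Fix $K\ge1$ and $\gamma\in(0,1)$, and let $a=\frac14\log(1+\gamma)$. There is $c>0$ such that, for all sufficiently large $Q$ and every vertex $v$ of a $(K,\gamma,Q)$-network,
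$$\sum_{H\ni v}\bar\zeta(H)e^{2a|H|}\le Q^{-c}.$$

*Proof.* Put $z=(1+\gamma)/Q$. For large $Q$ the summand is at most
$$(2K/Q)^{s(H)-1}\prod_{b\text{ light}}zw_b(H). \tag{4}$$
If $v$ is light, one of its at most $K$ parents is in the core. So, at the cost of a factor $K+1$, we may sum only over polymers with $v\in H^*$.

Fix $s=s(H)$. Also fix the number $r$ of edges in a maximal forest of virtual edges. We encode $H$ starting from a spanning tree $T$ of $H^*$ rooted at $v$.

A step of $T$ is *up* if it is real and goes to a parent, *down* if it is any other real step, and otherwise virtual. Up steps and virtual steps are cheap. Give a real step weight $2K/Q$, and a virtual step through $b$ weight $(2K/Q)zw_b$. Let $\ell=4K^4\log Q$. By (N1), the possible down steps from a vertex have total weight at most $\ell$. The possible up steps have total weight at most $\ell/Q$, and so do the possible virtual steps.

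There are at most $4^s$ rooted plane trees on $s$ vertices and at most $3^s$ assignments of step types. Given $T$, there are at most $2^{Ks}$ choices for the real edges of $H^*$. So the trees with at least $j$ cheap steps, together with these choices, have total weight at most
$$(12\cdot2^K\ell)^sQ^{-j}. \tag{5}$$

It remains to sum over the virtual edges outside $T$. By (N3), the sum of $\prod zw_b$ over all sets of virtual edges with ends in a nonempty set $X$ is at most
$$e^{zw(X)}\le Q^{(1-\gamma^2)(|X|-1)}. \tag{6}$$
We now choose $T$ in two ways.

*First choice.* Let $T$ contain a maximal forest of virtual edges. Then $T$ has exactly $r$ virtual steps, and every other virtual edge lies inside a component of that forest. By (5) and (6), the sum of (4) is at most
$$(12\cdot2^K\ell)^sQ^{-\gamma^2r}. \tag{7}$$

*Second choice.* Let $S$ be the set of vertices of $H$ that are a parent of one of their neighbours in $H$. These vertices lie in the core, and each can be entered by a cheap step. The earliest vertex of $H$ shows that $|S|\ge2$. A core vertex outside $S$ has at least three parents in $S$. Hence $s\le(K+1)|S|$ by (N2).

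Apply Lemma 3 to $H^*$, and then attach each remaining vertex, by a cheap step when possible. The resulting spanning tree has at least $(|S|-1)/4\ge\kappa s$ cheap steps, where $\kappa=1/(8K+8)$.

The ends of the virtual edges form a subset of $V(T)$ of size at most $2r$. There are at most $2^s$ choices for this subset. By (5) and (6), the sum of (4) is at most
$$(24\cdot2^K\ell)^sQ^{-\kappa s+2r}. \tag{8}$$

Use (7) if $r\ge\kappa s/4$, and (8) otherwise. In both cases the bound is at most $(24\cdot2^K\ell\,Q^{-\gamma^2\kappa/4})^s$. Summing over $r<s$ and $s\ge2$ proves the lemma. ∎

## 4. Proof of Theorem 2

We use the classical expansion of $P_G$ over bridgeless subgraphs, which goes back to Nagle [17]. Order the vertices so that each has at most $d$ parents. In part (a) this is possible by (E1).

First let $q\ge2$ be an integer, and colour the vertices independently and uniformly. Let $\delta_{xy}$ indicate that $x$ and $y$ have the same colour, and put $f_{xy}=(1-q\delta_{xy})/(q-1)$. Since $1-\delta_e=(1-1/q)(1+f_e)$,
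$$P_G(q)=q^{|V|}(1-1/q)^{|E|}\sum_{F\subseteq E}\zeta(F),\qquad \zeta(F)=\mathbb E\prod_{e\in F}f_e. \tag{9}$$

The weight $\zeta$ is multiplicative over components. It vanishes if $F$ has a bridge $xy$. Indeed, the conditional expectation of the factors on the side of $y$, given the colour of $y$, is constant by symmetry, and $f_{xy}$ has mean zero over that colour. So the sum in (9) is $\Xi$.

Averaging $f_{bx}f_{by}$ over the colour of $b$ gives $(q\delta_{xy}-1)/(q-1)^2$. For a polymer $H$ whose core has edge set $E^*$, it follows that
$$\zeta(H)=\prod_{e\in E^*}t_e\sum_{F\subseteq E^*}(-1/q)^{|E^*\setminus F|}q^{-\operatorname{rk}F}. \tag{10}$$
Here $t_e=-q/(q-1)$ for real edges, $t_e=q/(q-1)^2$ for virtual edges, and $\operatorname{rk}$ is the graphic rank. These expressions are rational in $q$, so the identities extend to all complex $q\ne0,1$.

Let $Q=|q|$ be large, and let $T$ be a spanning tree of $H^*$. We have $\operatorname{rk}F\ge|F\cap T|$, and there are at most $d\,s(H)$ real edges. Therefore
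$$|\zeta(H)|\le\Big(\frac2Q\Big)^{s(H)-1}\prod_{e\in E^*}|t_e|\Big(1+\frac1Q\Big)\le\Big(\frac3Q\Big)^{s(H)-1}\prod_{b\text{ light}}\frac{1+4/Q}{Q}. \tag{11}$$

**Part (a).** Take $\Gamma=G$ and all $w_b(x,y)=1$. By (E2), at most $d|X|$ vertices have three or more parents in $X$. At most $\Delta|X|/2$ vertices have exactly two. So for $|X|\ge2$,
$$w(X)\le(\Delta/2+d^3)|X|\le(\Delta+2d^3)(|X|-1).$$
If $Q\ge(1+\varepsilon)\Delta/\log\Delta$ and $\Delta$ is large, then $G$ is a $(d,\varepsilon/3,Q)$-network. By (11), Lemma 4 and Theorem KP, $P_G(q)\ne0$.

**Part (b).** The same computation without suppressing light vertices gives $|\zeta(H)|\le(3/Q)^{|H|-1}$. At most $2^{d|Y|}$ polymers have a given vertex set $Y$. By Theorem KP with $a=1$, it suffices to show that $\sum_Y(C/Q)^{|Y|-1}\le1$. Here $C=3(2^de^2)^2$, and $Y$ ranges over the vertex sets of polymers containing a given vertex $v$.

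Assume $\Delta\le Q\log Q/(16C)$. Apply Lemma 3 to the polymer itself, with up steps cheap. It gives a tree on $x\ge2$ vertices with at least $x/8$ up steps, and every other vertex of $Y$ is adjacent to this tree. As in (5), the trees contribute at most $(O_d(\log Q))^xQ^{-x/8}$. The other vertices contribute at most $(1+C/Q)^{\Delta x}\le Q^{x/16}$. The sum over $x\ge2$ tends to $0$ as $Q\to\infty$. Both requirements on $Q$ hold when $Q\ge C_d\Delta/\log\Delta$ with $C_d$ large. ∎

## 5. A decomposition into bounded blocks

In this section and the next, $G$ has Euler genus at most $g$ and maximum degree at most $\Delta\le(2-\varepsilon)q\log q$. The integer $q$ is large in terms of $\varepsilon$ and $g$. Put
$$\gamma=\varepsilon/8,\quad M=\lceil1/\gamma\rceil,\quad D=2dM,\quad R=DM,\quad\theta=\lceil(1-2\gamma)q\log q\rceil.$$

Consider an ordered partition of $V(G)$ into *blocks*, which need not be connected. Let $e(B,u)$ be the number of edges between a block $B$ and a vertex $u$. For distinct $u,v$ in blocks later than $B$, define
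$$\omega_B(u,v)=\min\{e(B,u),e(B,v)\}.$$
In all other cases let $\omega_B(u,v)=0$.

**Proposition 5.** In polynomial time one can find an ordered partition with the following properties.

**(B1)** Each block has at most $M$ vertices and sends at most $R$ edges to later blocks.

**(B2)** For every $X\subseteq V(G)$, at most $2d|X|$ blocks have three or more neighbours in $X$.

**(B3)** For any $k\ge1$ blocks, the sum of $\sum_B\omega_B(u,v)$ over pairs $\{u,v\}$ lying in two different ones of them is at most $(1-\gamma)(k-1)q\log q$.

*Proof.* We create the blocks in rounds and order them by round, arbitrarily within a round. We maintain (B1), regarding unassigned vertices as later. We also maintain the following property.

**(L)** The vertex set of each block $B$ carries an auxiliary tree $T_B$. For each edge $uv$ of $T_B$, at least $R^2$ blocks from earlier rounds are adjacent to both $u$ and $v$.

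*Step 1: (B1) and (L) imply (B2) for the blocks created so far.* By (B1), a block is counted in (L) for at most $R^2/2$ tree edges. By Hall's theorem we can assign to each tree edge two of its blocks, one red and one blue, with no block assigned twice.

Define the *red hull* of $B$ recursively as the union of $B$ and the red hulls of the red blocks assigned to $T_B$. By induction, each red hull is connected in $G$. The red assignments form a rooted forest on the blocks, whose roots are the non-red blocks. So non-red blocks have pairwise disjoint red hulls.

If a block has three neighbours in $X$, then its hull meets $X$ or has three neighbours in $X$. By (E2), at most $d|X|$ such blocks are non-red. Likewise at most $d|X|$ are non-blue. No block has both colours, so (B2) follows.

*Step 2: a density bound.* Let $U_t$ be the set of vertices unassigned at the start of round $t$. For $u,v\in U_t$, let $\omega^t(u,v)$ be the sum of $\omega_B(u,v)$ over blocks from earlier rounds. For $X\subseteq U_t$, let $\omega^t(X)$ be the sum of these weights over pairs in $X$.

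A block with exactly two neighbours $u,v$ in $X$ contributes at most $(e(B,u)+e(B,v))/2$ to $\omega^t(X)$. Every block contributes at most $R^2$. By Step 1,
$$\omega^t(X)\le(\Delta/2+2dR^2)|X|\le(1-\gamma)\theta|X|. \tag{12}$$
The last inequality uses $\Delta/2\le(1-4\gamma)q\log q$.

*Step 3: one round.* Let $U^+$ be the set of vertices of degree greater than $D$ in $G[U_t]$. By (E1), $|U^+|\le|U_t|/(2M)$. Partition $U_t$ into a possibly empty set $U_{t+1}\supseteq U^+$ and nonempty new blocks $B_1,\dots,B_m$ so as to maximize
$$\omega^t(U_{t+1})+\sum_i\omega^t(B_i)+\theta m.$$
To compute this partition, contract $U^+$ to one vertex, or add an isolated vertex if $U^+$ is empty. The task is then to maximize the weight inside parts plus $\theta$ times the number of parts. This is Cunningham's optimal attack problem, which is solvable in polynomial time [8]. The same optimization describes the Potts model as $q\to\infty$ [2].

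Splitting $B_i$ into singletons cannot improve the objective, so $\omega^t(B_i)\ge\theta(|B_i|-1)$. With (12) this gives $|B_i|\le1/\gamma$. Since $B_i$ avoids $U^+$, (B1) follows.

Similarly $\omega^t(U_{t+1})\ge\theta(|U_{t+1}|-|U^+|)$. With (12) this gives $|U_{t+1}|\le|U^+|/\gamma\le|U_t|/2$. So the process terminates.

Splitting $B_i$ in two cannot improve the objective either, so every cut of $B_i$ has $\omega^t$-weight at least $\theta$. The pairs of weight at least $\theta/M^2$ therefore connect $B_i$. Each such pair is adjacent to at least $\theta/(M^2R)\ge R^2$ earlier blocks. This proves (L).

*Step 4: proof of (B3).* Assume $k\ge2$, and let $k_t$ of the chosen blocks come from round $t$. Charge each pair $\{u,v\}$ to the round of the earlier of its two blocks.

Merging the $k_t$ blocks into $U_{t+1}$ cannot improve the objective. So the pairs charged to round $t$ have total $\omega^t$-weight at most $\theta k_t$. For the last round with $k_t>0$, merging the $k_t$ blocks with each other gives the better bound $\theta(k_t-1)$.

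The only other contributions to a pair charged to round $t$ come from blocks $B$ of round $t$ itself. A vertex assigned in that round is adjacent to at most $D$ such blocks, and each contributes at most $R$ to the pairs containing that vertex. These contributions total at most $kMDR=kR^2$. So the whole sum is at most
$$\theta(k-1)+kR^2\le(1-\gamma)(k-1)q\log q.\qquad∎$$

Let $\Gamma$ be the ordered simple graph whose vertices are the blocks, two being adjacent if an edge of $G$ joins them. For distinct parents $A,A'$ of $B$, put
$$w_B(A,A')=\sum_{u\in A,\,v\in A'}\omega_B(u,v)\in[1,R^2].$$
By Proposition 5, $\Gamma$ is a $(K,\gamma,q)$-network for every sufficiently large constant $K=K(\varepsilon,g)$.

## 6. Proof of Theorem 1(a)

In Sections 6.1 and 6.2, implicit constants in estimates depend only on $\varepsilon$ and $g$. Running times may also depend on $q$.

### 6.1 Fixed patterns

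A *pattern* $\xi_B$ is a partition of the block $B$ into independent sets of $G$. Let $\Omega(\xi_B)$ be the set of colourings of $B$ whose nonempty colour classes are exactly these sets. It is a single orbit under permutations of the colours.

For $\xi=(\xi_B)_B$, let $Z(\xi)$ count the proper colourings of $G$ with these patterns. Then $P_G(q)=\sum_\xi Z(\xi)$.

Fix $\xi$, and choose each $\sigma_B\in\Omega(\xi_B)$ independently and uniformly. For $AB\in E(\Gamma)$, let $J_{AB}$ indicate that some edge between $A$ and $B$ is monochromatic. Put
$$p_{AB}=\mathbb EJ_{AB}\le R/q,\qquad f_{AB}=\frac{p_{AB}-J_{AB}}{1-p_{AB}}.$$
By symmetry, $\mathbb E[J_{AB}\mid\sigma_A]=\mathbb E[J_{AB}\mid\sigma_B]=p_{AB}$. The argument about bridges after (9) applies again, since each $\Omega(\xi_B)$ is a single orbit. Hence
$$Z(\xi)=\prod_B|\Omega(\xi_B)|\prod_{AB\in E(\Gamma)}(1-p_{AB})\cdot\Xi_\xi, \tag{13}$$
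where $\Xi_\xi$ has polymer weights $\zeta_\xi(H)=\mathbb E\prod_{AB\in E(H)}f_{AB}$.

**Lemma 6.** If $K=K(\varepsilon,g)$ is large enough, then $|\zeta_\xi|\le\bar\zeta$ for all $\xi$, with $\bar\zeta$ given by (3) and $Q=q$.

*Proof.* For a real edge, $|f_{AB}|\le1$. The conditional mean of $|f_{AB}|$ given either end is $2p_{AB}\le2R/q$.

Let $B$ be light, with neighbours $A,A'$ in $H$. Averaging over $\sigma_B$ gives the virtual edge the factor
$$h=\frac{\mathbb E[J_{AB}J_{A'B}\mid\sigma_A,\sigma_{A'}]-p_{AB}p_{A'B}}{(1-p_{AB})(1-p_{A'B})}.$$
Take $u\in A$ and $v\in A'$, and consider the probability that both have a monochromatic edge to $B$. If $\sigma_u=\sigma_v$, it is at most $\omega_B(u,v)/q$. Otherwise it is at most $e(B,u)e(B,v)/(q(q-1))$. Therefore
$$|h|\le(1-R/q)^{-2}\Big(\frac1q\sum_{u\in A,\,v\in A'}\omega_B(u,v)\mathbf 1[\sigma_u=\sigma_v]+\frac{2R^2}{q^2}\Big).$$
Since $w_B(A,A')\ge1$, we get $|h|\le(1+O(1/q))\,w_B(A,A')/q$. Also, the conditional mean of $|h|$ given either end is $O(w_B(A,A')/q^2)$.

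Choose a spanning tree of $H^*$. Bound the factors outside the tree by their maxima, and average the tree factors from the leaves inward. This gives (3). ∎

By Lemmas 4 and 6 and Theorem KP,
$$\log\Xi_\xi=\sum_Y\Psi_Y(\xi).$$
Each $\Psi_Y$ is real and depends only on the patterns in $Y$. The bounds $\bar\Psi_Y$ do not depend on $\xi$ and satisfy (2) with $\eta=q^{-c}$.

### 6.2 Summing over patterns

Let $\nu$ be the number of blocks and $\delta\in(0,1)$ the desired relative error. Define $W(\xi)$ by (13), keeping only the terms $\Psi_Y$ with
$$|Y|\le m=\lceil a^{-1}\log(10\nu/\delta)\rceil.$$
By (2), $|\log W(\xi)-\log Z(\xi)|\le\delta/10$. So it suffices to approximate $\sum_\xi W(\xi)$.

As in [15], the retained terms are computable in polynomial time. For fixed $q$ the graph $\Gamma$ has bounded degree, so its connected sets of size at most $m$ can be listed in time $\operatorname{poly}(\nu)2^{O_q(m)}$. For each of them,
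$$\Psi_Y=\sum_{Y'\subseteq Y}(-1)^{|Y\setminus Y'|}\log\Xi_\xi(Y')$$
can be evaluated by brute force in $2^{O_q(m)}$ operations. Polynomially many bits make rounding errors negligible.

Consider the heat-bath dynamics on patterns for the distribution proportional to $W$. We verify Hayes's spectral condition [13].

If two sets of log-weights differ pointwise by at most $x$, the corresponding distributions have total variation distance at most $2x$. So changing $\xi_B$ changes the conditional law of $\xi_A$, for $A\ne B$, by at most
$$\mathsf I_{AB}=\frac{4R}q\mathbf 1[AB\in E(\Gamma)]+4\sum_{Y\ni A,B}\bar\Psi_Y.$$
Put $\mathsf I_{AA}=0$.

The adjacency matrix of $\Gamma$ is $L+L^{\mathsf T}$, where $L$ records parents. By (N1), $L$ has row sums at most $K$ and column sums at most $Kq\log q$. So the spectral radius of $\Gamma$ is at most $2K\sqrt{q\log q}$. The second part of $\mathsf I$ is symmetric, and by (2) its row sums are at most $4q^{-c}/a$. Thus, for large $q$,
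$$\|\mathsf I\|_2\le8RK\sqrt{\frac{\log q}{q}}+\frac{4q^{-c}}a\le\frac12.$$

Couple two copies of the dynamics by updating the same block and coupling the new patterns optimally. The vector $x_t$ of disagreement probabilities satisfies, entrywise,
$$x_{t+1}\le(1-1/\nu)x_t+\mathsf Ix_t/\nu.$$
Hence $\|x_t\|_1\le\nu e^{-t/(2\nu)}$, and the chain mixes rapidly. The same proof applies when any set of patterns is held fixed.

Finally we use the standard reduction from counting to sampling. Fix the patterns one block at a time, each time choosing the value most frequent in a sample from the current conditional law. A block has at most $M^M$ patterns, so with high probability each chosen value has conditional probability at least $1/(2M^M)$. Polynomially many samples estimate each of these probabilities to relative error $\delta/(10\nu)$. Dividing the final weight $W(\xi)$ by the product of the estimates gives the required approximation. ∎

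## 7. Proof of Theorem 1(b)

Fix $q\ge4$ and $\Delta$ satisfying (1). Constants in this section depend on $q$ and $\Delta$. Put $t=\lfloor\Delta/4\rfloor$ and $y=((q-1)/(q-2))^t$. Since $y\ge e^{t/q}$, condition (1) holds when $\Delta\ge(2+\varepsilon)q\log q$ and $q$ is large.

We start from the same optimization problem as Guo and Zhang [12]. To bound the degree we use gadgets with phases, an approach due to Sly [18] and used in the plane by Goldberg, Jerrum and McQuillan [10].

### 7.1 The gadget

For integers $J,r\ge1$, let $\Lambda$ be the square grid on $\{0,\dots,5r(J+1)\}^2$. The *gadget* is obtained by replacing each edge of $\Lambda$ with $t$ paths of length two. Its *ports* are the vertices $(5rj,0)$ for $1\le j\le J$. They lie on the outer face and have degree $3t\le\Delta-1$.

For $\lambda\in[0,1]$, define the *ideal law* of the port colours as follows. Choose a uniform colour, called the *phase*. Independently, each port copies the phase with probability $\lambda$ and otherwise takes a fresh uniform colour.

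**Lemma 7.** There are constants $c,C>0$ with the following property. For all $J$ and all large $r$, there is $\lambda\in[c,1]$ such that the port colours in a uniform proper colouring of the gadget are within total variation distance $C(Jr)^5e^{-cr}$ of the ideal law.

*Proof.* Summing over the midpoints of the paths leaves the ferromagnetic Potts model on $\Lambda$, with weight $y$ for each monochromatic edge. This model is obtained by colouring the clusters of the free random-cluster measure independently and uniformly, at
$$p=1-1/y>\sqrt q/(1+\sqrt q).$$
We use the standard monotonicity, FKG and duality properties of this measure [11]. Distances are in the maximum norm.

Beffara and Duminil-Copin [4] and Alexander [1] give the following fact; see [6, Section 2] for this formulation. Below $\sqrt q/(1+\sqrt q)$, in a square box with any boundary condition, the probability that two given vertices are joined by an open path inside the box decays exponentially in their distance, uniformly in the box.

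A *dual path* will mean a path through bounded faces that crosses only closed edges. By duality, at our value of $p$ and in any square box with free boundary,
$$\Pr[\text{a dual path joins two given faces at distance }j]\le C_1e^{-c_1j}. \tag{14}$$
So, in a square box no larger than $\Lambda$, a dual path of diameter at least $r/2$ exists with probability at most $\epsilon_r=C_2(Jr)^4e^{-c_1r/2}$.

For a port $x$, let $E_x$ be the event that its cluster reaches distance $r$ from $x$. Let $\Lambda_x=x+[-2r,2r]\times[0,4r]$. Let $\phi^0$ be the free measure on $\Lambda_x$, and let $\phi^1$ be the measure with the left, top and right sides wired together. Put $\lambda=\phi^0(E_x)$, which does not depend on $x$.

*The number $\lambda$ is bounded below.* By (14), there is a constant $r_0$ such that, with probability at least $1/2$, no dual path joins a bottom face left of $x$ to a bottom face right of $x+(r_0,0)$. By FKG, with probability bounded below this holds and the segment from $x$ to $x+(r_0,0)$ is open. Then $E_x$ occurs, since otherwise the outer boundary of the cluster of $x$ would contain such a dual path.

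*The events $E_x$ are nearly independent.* An *arch* is an open path in $\Lambda_x$ that joins the bottom side left of $x$ to the bottom side right of $x$ and stays at distance greater than $r$ from $x$. By planar duality, an arch exists with $\phi^0$-probability at least $1-\epsilon_r$.

Given the outermost arch, the edges beneath it have the random-cluster law with the arch wired. This law dominates the restriction of $\phi^1$ to those edges. Hence $\lambda\ge(1-\epsilon_r)\phi^1(E_x)$.

By monotonicity, the probability of $E_x$ in $\Lambda$, given any configuration outside $\Lambda_x$, lies in $[\lambda,\lambda+\epsilon_r]$. The events for the other ports are determined outside $\Lambda_x$. So the indicators of the $E_x$ are within total variation distance $J\epsilon_r$ of independent Bernoulli$(\lambda)$ variables.

*There is at most one large cluster.* Suppose there is no dual path of diameter at least $r/2$ in $\Lambda$. Two distinct clusters are separated by a minimal cut of closed edges. This cut is a cycle of the dual graph, possibly through the outer face, so it lies in a box of side at most $r/2+2$. The rest of $\Lambda$ is connected, so one side of the cut lies in that box. Thus all ports for which $E_x$ occurs belong to one cluster.

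A port for which $E_x$ fails shares its cluster with no other port. Colouring the clusters now proves the lemma. ∎

### 7.2 The reduction

In planar correlation clustering we are given a planar loopless multigraph with edges labelled $+$ or $-$. We seek a partition of the vertices that minimizes the number of $+$ edges between parts plus the number of $-$ edges inside parts. Computing this minimum is NP-hard [21]; see also [3, 12].

The parts may be taken connected. By the four colour theorem, the minimum is therefore attained by a partition into at most $q$ classes.

Call the $+$ edges *soft*. Replace each $-$ edge $uv$ by a soft edge $uz$ and a *hard* edge $zv$, where $z$ is a new vertex. The minimum now equals $\mathrm{opt}$, the least number of bichromatic soft edges in a map from the vertices to $[q]$ with no monochromatic hard edge.

Let this instance have $n$ vertices, $m_s$ soft edges and $m_h$ hard edges. We may assume that $N=n+m_s+m_h$ is large. Put
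$$k=N^2,\qquad k'=N^4,\qquad J=N^5,\qquad r=N^6.$$
Replace each vertex by a gadget. Replace each soft edge by $k$ paths of length two between ports, and each hard edge by $k'$ edges between ports. Use each port at most once and follow the planar embedding. The resulting graph $G$ is simple and planar, has polynomial size, and has maximum degree at most $\Delta$.

Let $Z_0$ be the number of proper colourings of one gadget. Colour the gadgets independently and uniformly. Then $P_G(q)=Z_0^n\,\mathbb EF$, where $F$ is a product with one factor for each link. A soft link contributes $q-2+\mathbf 1[\text{equal ends}]$, and a hard link contributes $1-\mathbf 1[\text{equal ends}]$.

Under the ideal law the links are independent given the phases. The two ends of a link agree with probability
$$\lambda^2\,\mathbf 1[\text{equal phases}]+(1-\lambda^2)/q.$$
Put
$$u=q-2+\lambda^2+\frac{1-\lambda^2}q,\qquad v=1-\frac{1-\lambda^2}q,\qquad \alpha=\frac u{u-\lambda^2},\qquad\beta=\frac{v-\lambda^2}v.$$
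Then $1+c^2/q\le\alpha\le2$ and $0\le\beta\le1-c^2$. The ideal expectation of $F$ is
$$u^{km_s}v^{k'm_h}q^{-n}\sum_{\varphi\in[q]^n}\alpha^{-k\,\mathrm{cut}(\varphi)}\beta^{k'\,\mathrm{bad}(\varphi)}, \tag{15}$$
where $\mathrm{cut}$ counts bichromatic soft edges and $\mathrm{bad}$ counts monochromatic hard edges.

Since $\beta^{k'}\le2^{-N^3}\le\alpha^{-k\,\mathrm{opt}}$, the sum in (15) lies between $\alpha^{-k\,\mathrm{opt}}$ and $q^n\alpha^{-k\,\mathrm{opt}}$. In particular, (15) is at least $e^{-O(N^5)}$.

We have $0\le F\le q^{N^3}$. By Lemma 7, the true expectation differs from (15) by $e^{-\Omega(N^6)}$, which is negligible. Therefore
$$\log P_G(q)=n\log Z_0+m_s\,k\log u+m_h\,k'\log v-\mathrm{opt}\cdot k\log\alpha+O(n). \tag{16}$$

With the same parameters $k,k',J,r$, formula (16) also holds for four test instances:

- a single vertex;
- two vertices joined by a soft edge;
- two vertices joined by a hard edge;
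- two vertices joined by one edge of each kind.

Their optima are $0,0,0,1$. Factor-$2$ approximations for these four instances determine $\log Z_0$, $k\log u$, $k'\log v$ and $k\log\alpha$, each to within $O(1)$.

A factor-$2$ approximation of $P_G(q)$ then determines $\mathrm{opt}\cdot k\log\alpha$ to within $O(N)$. Since $k\log\alpha=\Theta(N^2)$ and $\mathrm{opt}\le N$, rounding recovers $\mathrm{opt}$. ∎
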